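\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\title{\bf A Chung-type law of the iterated logarithm for random multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $f$ be a Rademacher or Steinhaus random multiplicative function and let $M^*(x)=\max_{z\le x}|\sum_{m\le z}f(m)|$. We find the exponent in Chung's law of the iterated logarithm (LIL) for these sums:
$$
\liminf_{x\to\infty}\frac{\log (M^*(x)/\sqrt x)}{\log\log\log x}=-\frac34\quad a.s.
$$
For independent summands the answer is $-1/2$. We also count the scales at which $M^*$ is small. For $0<\beta<1/2$, the proportion of $k\le N$ with $M^*(e^k)\le e^{k/2}(\log k)^{-1/4-\beta}$ is, in probability,
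$$
\exp\big(-(\log N)^{2\beta+o(1)}\big).
$$
Consequences for the range and the local time are given in the Rademacher case.
\end{abstract}

\section{Introduction}

Random multiplicative functions go back to Wintner \cite{W}, who proposed them as a model for the M\"obius function. Let $f(p)$, $p$ prime, be independent. In the \emph{Rademacher} model they are uniform on $\{-1,1\}$, and $f$ is multiplicative and supported on squarefree integers. In the \emph{Steinhaus} model they are uniform on the unit circle, and $f$ is completely multiplicative. Put
$$
M(x)=\sum_{m\le x}f(m),\qquad M^*(x)=\max_{z\le x}|M(z)|.
$$
The process $M$ is not Markov and its increments are dependent. An old problem asks what becomes of the LIL for it.

For the large values the exponent is now known. After work of Hal\'asz \cite{Hal} and of Lau, Tenenbaum and Wu \cite{LTW}, Harper \cite{H3} showed that $|M(x)|$ almost surely reaches $\sqrt x(\log\log x)^{1/4+o(1)}$ for arbitrarily large $x$. The matching upper bound is due to Durkan and Pearce-Crump \cite{DP} and Verreault \cite{V}; see also \cite{BI}. For the typical size, Harper \cite{H1} proved that $E|M(x)|\asymp\sqrt x(\log\log x)^{-1/4}$.

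The classical theory has a second half, which describes how small the running maximum can be. For simple random walk $S$, Chung \cite{Ch} obtained
$$
\liminf_{x\to\infty}x^{-1/2}(\log\log x)^{1/2}\max_{m\le x}|S_m|=\pi/\sqrt8\quad a.s.
$$
Laws of this type for iterated Brownian motion and for $\alpha$-time Brownian motion are the subject of Hu, Pierre-Loti-Viaud and Shi \cite{HPS} and of Nane \cite{N}. To our knowledge this half of the problem has remained open for $M$, and we have not seen a conjectured exponent. The lower bounds of \cite{Hal,H3} concern a sequence of exceptional $x$, and the moment estimates of \cite{H1} do not see the rare events involved. Our main result determines the exponent.

\begin{theorem}\label{main}
In both models, for every $\eps>0$,
\begin{align}
\liminf_{x\to\infty}x^{-1/2}(\log\log x)^{3/4+\eps}M^*(x)&=\infty\quad a.s.,\label{low}\\
\liminf_{x\to\infty}x^{-1/2}(\log\log x)^{3/4-\eps}M^*(x)&=0\quad a.s.\label{up}
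\end{align}
\end{theorem}

We do not decide the case $\eps=0$. The next theorem treats the exponents between $1/4$ and $3/4$. It is a small deviation estimate along a single path.

\begin{theorem}\label{freq}
Let $0<\beta<1/2$, and let $S_\beta(N)$ be the number of integers $3\le k\le N$ such that
\begin{equation}\label{Ek}
M^*(e^k)\le e^{k/2}(\log k)^{-1/4-\beta}.
\end{equation}
In both models, for every $\eps>0$, with probability tending to $1$ as $N\to\infty$,
$$
N\exp\big(-(\log N)^{2\beta+\eps}\big)\le S_\beta(N)\le N\exp\big(-(\log N)^{2\beta-\eps}\big).
$$
\end{theorem}

In the Rademacher model $M$ is a walk on $\mathbb Z$. Let $R(x)$ be the number of sites it visits up to time $x$, and let $\ell(a,x)=\#\{1\le m\le x:M(m)=a\}$.

\begin{corollary}\label{cor}
In the Rademacher model, \eqref{low} and \eqref{up} hold with $R$ in place of $M^*$, and for every $\eps>0$
$$
\limsup_{x\to\infty}\frac{\max_a\ell(a,x)}{\sqrt x(\log\log x)^{3/4-\eps}}=\infty\quad a.s.
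$$
\end{corollary}

The plan of the proof is taken from Nane \cite{N}, who follows \cite{HPS}. One freezes the inner layer of a process with two layers of randomness and applies Brownian small deviation estimates to the outer layer. The Borel--Cantelli lemma then gives one bound, and a second moment argument over distant scales gives the other. Only this plan is borrowed; see \cite{AL} for a correction to \cite{N} when the inner process has jumps. For us the inner layer consists of the primes up to about $x^{2/3}$. It makes the outer layer run at speed $(\log\log x)^{-1/2+o(1)}$, which adds $1/4$ to Chung's exponent $1/2$.

Conditioning on small primes goes back to \cite{Hal}. Harper \cite{H3} showed that the large primes then produce a nearly Gaussian process whose spectral measure is a critical multiplicative chaos. Two difficulties remain. The integers with no large prime factor contribute as much as the others. Also, heavy parts of the chaos correlate distant scales, and we need near independence for very rare events. We deal with both by splitting off only a \emph{part} of the Gaussian process, with an evenly spread spectral measure whose Fourier transform is small at large arguments (Theorem \ref{dec}). Everything else is frozen, and is then cancelled by a Cameron--Martin shift of that part.

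The Gaussian part is constructed in \S2. Theorems \ref{main} and \ref{freq} are proved in \S3, and Corollary \ref{cor} in \S4.

\section{A Gaussian part of the partial sums}

Section 2.1 fixes notation and collects tools. In section 2.2 we bound the increments of $M$. The spectral measure is built in section 2.3, and the decomposition of $M$ in section 2.4.

\subsection{Preliminaries}

Throughout, $X$ is large and
\begin{gather*}
L=\log X,\quad n=\log L,\quad b=\lceil(\log n)^2\rceil,\quad \sigma=b/L,\quad X'=Xe^{1/\sigma},\\
T=\lceil n^3\rceil,\qquad \gamma=n^{-1/2}\exp(-(\log n)^{3/4}).
\end{gather*}
A quantity is \emph{negligible} if it is $O_A(n^{-A})$ for every $A$; an example is $e^{-cb}$. The positive constants $c,C$ may change from line to line. Gaussian processes that approximate sums of $f$ are real in the Rademacher model, and complex and circularly symmetric in the Steinhaus model. We enlarge the probability space when needed.

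Let $M_y$ be the part of $M$ coming from integers with no prime factor above $y$. Its Dirichlet series is $F_y(s)=\prod_{p\le y}(1+f(p)p^{-s})$ in the Rademacher model and $F_y(s)=\prod_{p\le y}(1-f(p)p^{-s})^{-1}$ in the Steinhaus model. Thus
\begin{equation}\label{mellin}
\int_0^\infty M_y(z)z^{-s-1}dz=F_y(s)/s,\qquad \re s>0.
\end{equation}

We use three standard inequalities. Let $d_q$ be the $q$-fold divisor function. For even $q\ge2$, hypercontractivity (see \cite{H2}) gives
\begin{equation}\label{hyp}
\Big\|\sum a_mf(m)\Big\|_q^2\le\sum|a_m|^2d_{q-1}(m).
\end{equation}
If $g$ is multiplicative and $0\le g\le d_q$, then by Shiu's theorem \cite{Sh}
\begin{equation}\label{shiu}
\sum_{z-h<m\le z}g(m)\ll_q\frac h{\log z}\exp\Big(\sum_{p\le z}\frac{g(p)}p\Big),\qquad z\ge2,\ z^{1/10}\le h\le z.
\end{equation}
If a continuous centered Gaussian process on an interval of bounded length satisfies $E|Z(t)-Z(t')|^2\le a|t-t'|$, then chaining gives, for $0<h\le1$ and $u>0$,
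\begin{equation}\label{chain}
P\Big[\sup_{|t-t'|\le h}|Z(t)-Z(t')|>u\sqrt{ah}\Big]\ll h^{-1}e^{-cu^2}.
\end{equation}

Write $\osc(I)$ for the maximum of $|\sum_{m\in I'}f(m)|$ over subintervals $I'$ of $I$. Estimates like the following one appear in \cite{LTW}.

\begin{lemma}\label{osc}
Let $I\subset(0,3X^2]$ be an interval that starts at $0$ or has length at least $X^{1/4}$. Then $\|\osc(I)\|_4\ll L^2|I|^{1/2}$.
\end{lemma}

\begin{proof}
Bisect $I$ repeatedly. The integers of a subinterval are those of a disjoint union of at most two pieces from each of $O(L)$ generations. By \eqref{hyp} and \eqref{shiu}, the largest sum in one generation has squared $L^4$ norm at most $\sum_{m\in I}d_3(m)\ll L^2|I|$.
\end{proof}

\begin{lemma}\label{couple}
Let $2\le v_0<v_1$. The variables $f(p)$, $e^{v_0}<p\le e^{v_1}$, can be coupled with a standard Brownian motion $W$ so that, with probability $1-O(e^{-c\sqrt{v_0}})$,
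$$
\Big|\sum_{e^{v_0}<p\le e^v}f(p)-\int_{v_0}^ve^{w/2}w^{-1/2}dW(w)\Big|\le e^{v/2-c\sqrt v}\qquad(v_0\le v\le v_1).
$$
The coupled pair can be taken independent of all the other $f(p)$.
\end{lemma}

\begin{proof}
The partial sums $S_j$ of bounded centered i.i.d. vectors can be coupled with a Brownian motion $B$ of the same covariance so that, for all $N$,
$$P\Big[\max_{j\le N}|S_j-B(j)|>N^{1/3}\Big]\ll1/N.$$
This is a weak form of the theorems of \cite{KMT,Z}, applied on dyadic blocks. By the prime number theorem, the number of primes in $(e^{v_0},e^v]$ is $A(v)+O(e^{v-c_1\sqrt v})$, where $A(v)=\int_{v_0}^ve^ww^{-1}dw$. On each range $j\le v\le j+1$, use \eqref{chain} and scaling to replace this number by $A(v)$ in the argument of $B$. The error is at most $e^{j/2-c_1\sqrt j/4}$ except with probability $O(e^{-j})$. Finally, $B(A(v))$ is a stochastic integral of the stated form.
\end{proof}

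\subsection{The increments}

In this section $y=e^{1/\sigma}$ and $s=\frac12+i\tau$. The first lemma is a crude version of Harper's barrier estimate \cite{H1}, uniform in $\tau$.

\begin{lemma}\label{barrier}
There is an event $\mathcal E$ of probability $1-O(n^{-2})$, determined by the $f(p)$ with $p\le y$, such that
$$
\sigma E[1_{\mathcal E}|F_y(s)|^2]\ll n^{-1/2}\log n\qquad(|\tau|\le T).
$$
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event that $|F_z(s)|\le n^3\log z$ for all $2\le z\le y$ and $|\tau|\le T$. Orthogonality gives $E|F_z(s)|^2\asymp\log z$ and $E|F_z'(s)|^2\ll(\log z)^3$. Integrating the derivative of $|F_z|^2$, we get $E\sup_{|\tau|\le T}|F_z(s)|^2\ll T(\log z)^2$. This supremum is a submartingale in $z$. Doob's inequality on $O(n)$ ranges $[\sqrt z,z]$ shows that $P[\mathcal E^c]\ll n^{-2}$.

Fix $\tau$, and let $Q$ be the probability measure with density proportional to $|F_y(s)|^2$. We must show that $Q[\mathcal E]\ll n^{-1/2}\log n$. Let $\xi_p$ be the logarithm of the modulus of the Euler factor at $p$. Under $Q$ the $\xi_p$ are independent and uniformly bounded. Taylor expansion gives
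$$
E_Q\xi_p=\frac{1+\chi_p/2}p+O(p^{-3/2}),\qquad \operatorname{Var}_Q\xi_p=\frac{1+\chi_p}{2p}+O(p^{-3/2}),
$$
where $\chi_p=0$ in the Steinhaus model and $\chi_p=\cos(2\tau\log p)$ in the Rademacher model. In the latter case, the classical bound $1/\zeta(a+it)\ll\log(2+|t|)$ for $a>1$ gives
$$
\sum_{p\le z}\chi_p/p=\log|\zeta(1+1/\log z+2i\tau)|+O(1)\ge-C\log n.
$$
So on $\mathcal E$ the centered sums $S_z=\sum_{p\le z}(\xi_p-E_Q\xi_p)$, $z\le y$, are all at most $a=C'\log n$. Call this last event $B$. The same bound gives $\operatorname{Var}_QS_y\asymp n$, so $E_Q(a-S_y)^+\gg\sqrt n$ by the Berry--Esseen theorem.

Optional stopping at the first passage above $a$ yields $E_Q[(a-S_y)^+1_B]\le a+O(1)$. Both factors are decreasing functions of the $\xi_p$. By Harris's inequality the left side is $\gg\sqrt n\,Q[B]$, and the lemma follows.
\end{proof}

\begin{proposition}\label{mod}
Fix $\eps>0$. Uniformly for $X\le x\le X'$ and $1\le D\le n$, with probability $1-o(1)$,
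$$
\sup\{|M(z)-M(z')|:\ 0\le z,z'\le x,\ |z-z'|\le x/D\}\le n^{-1/4+\eps}\sqrt{x/D}.
$$
\end{proposition}

\begin{proof}
Fix an even $q\ge\max(8,2/\eps)$. The intervals of level $j$ are the dyadic subintervals of $(0,x]$ of length $h_j=x2^{-j}$. Choose $j_0,j_1$ with $2^{j_0}\le D<2^{j_0+1}$ and $2^{j_1}\asymp L^{30}$. By Lemma \ref{osc}, the largest oscillation at level $j_1$ has $L^4$ norm $O(\sqrt x/L)$. It remains to bound the sum over $j_0\le j\le j_1$ of the largest increment of $M$ at level $j$.

For an interval $(a,a']$ of level $j$ put $\Delta(z)=M_y(a'/z)-M_y(a/z)$. Then
$$
M(a')-M(a)=\Delta(1)+{\sum_m}'f(m)\Delta(m),
$$
where $\sum'$ runs over $m>1$ with no prime factor up to $y$. The number of integers up to $x$ with no prime factor above $y$ is $\ll x\exp(-\log x/(2\log y))\le xe^{-b/2}$; see \cite[Chapter III.5]{Te}. This bounds the sum of $E|\Delta(1)|^2$ over one level. There are $O(n)$ levels, so the expected contribution of the terms $\Delta(1)$ is a negligible multiple of $\sqrt x$.

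Condition on the $f(p)$ with $p\le y$. By \eqref{hyp}, the squared conditional $L^q$ norm of $\sum'f(m)\Delta(m)$ is at most $\sum'd_{q-1}(m)|\Delta(m)|^2$. Let $\eta=L^{-q-100}$, and average the inequality
$$|\Delta(m)|^2\le2|\Delta(z)|^2+2|\Delta(m)-\Delta(z)|^2$$
over $m\le z\le me^\eta$ with respect to $dz/z$. By orthogonality, the expected contribution of the second term is $\ll\sum d_q(l)$, where $l$ runs over the positive integers in $(a-\eta x,a]\cup(a'-\eta x,a']$. This is $O(xL^{-100})$. So the total $\mathcal R$ of these contributions, over all intervals of all our levels, satisfies $E\mathcal R\ll xL^{-70}$.

By \eqref{shiu}, \eqref{mellin} and Plancherel's theorem, the first term contributes
$$
\ll b^q\sigma\int_0^\infty|\Delta(z)|^2dz=\frac{b^q\sigma}{2\pi}\int|F_y(s)|^2\frac{|(a')^s-a^s|^2}{|s|^2}d\tau.
$$
The last fraction is at most $4\min(h_j^2/a',a'/|s|^2)$. Hence, for all intervals of level $j$ at once, this expression is $\ll b^qV_j$, where
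$$
V_j=\sigma\sum_{i=0}^j\int|F_y(s)|^2\min(h_j^2/h_i,\ h_i/|s|^2)\,d\tau.
$$
We use Lemma \ref{barrier} for $|\tau|\le T$, and $\sigma E|F_y(s)|^2\ll1$ elsewhere. Since $\min(h_j,x/T)\le x2^{-j/2}n^{-3/2}$, we get
$$
E[1_{\mathcal E}V_j]\ll(j+1)\,x\,\big(2^{-j}n^{-1/2}\log n+2^{-j/2}n^{-3/2}\big).
$$
The largest of the $2^j$ sums at level $j$ has conditional mean $\ll2^{j/q}(b^qV_j+\mathcal R)^{1/2}$. Take expectations on $\mathcal E$, sum over $j$ and use $D\le n$. The result is at most $n^{-1/4+1/q+o(1)}\sqrt{x/D}$, and Markov's inequality completes the proof.
\end{proof}

\subsection{The spectral measure}

From now on $s=\frac12+\sigma+i\tau$ and $y=X^{2/3}$. Call a measure $\nu$ on $[-T,T]$ \emph{admissible} if it has a density, which is even in the Rademacher model, and
\begin{align}
\nu([k/b,(k+1)/b])&=\gamma/b&&(k\in\mathbb Z,\ -Tb\le k<Tb),\label{mass}\\
\Big|\int e^{i\tau\Delta}d\nu(\tau)\Big|&\le n^{-20}&&(L^{0.6}\le|\Delta|\le L).\label{four}
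\end{align}
For instance, $\gamma\,d\tau$ is admissible.

\begin{proposition}\label{spec}
With probability $1-O(n^{-2})$ there is an admissible $\nu$ such that
\begin{equation}\label{dom}
d\nu(\tau)\le(bL)^{-1}|F_y(s)|^2d\tau.
\end{equation}
It is constructed from the $f(p)$ with $p\le y$ and from auxiliary variables, all independent of the larger primes.
\end{proposition}

We first treat a Gaussian model. Put $r=n-3\log b$, $\delta=e^{-r/2}$ and $\kappa(\theta)=(1-|\theta|)^+$. Let $\Xi$ be the continuous centered real Gaussian field with
$$
E\,\Xi_t(\theta)\Xi_{t'}(\theta')=\int_0^{t\wedge t'}\kappa(e^w(\theta-\theta'))\,dw.
$$
Define
\begin{equation}\label{lam}
\mu(\theta)=e^{\sqrt2\,\Xi_r(\theta)-r},\qquad
\lambda(\theta)=\mu(\theta)\min\Big(1,\ n^{-100}\Big/\int_{\theta-\delta}^{\theta+\delta}\mu\Big).
\end{equation}
The process $\lambda$ is stationary, and its restrictions to sets at mutual distance at least $2$ are independent. Its integral over any interval of length $\delta$ is at most $n^{-100}$.

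Part (a) of the next lemma uses the usual barrier method for critical chaos \cite{AS,DRSV,H1}. For related work on Fourier coefficients of chaos, see \cite{GV,H3}.

\begin{lemma}\label{chaos}
\emph{(a)} $P[\int_0^1\lambda\ge cn^{-1/2}]\ge c$.

\emph{(b)} With probability $1-O(n^{-10})$, we have $|\int_0^1\lambda(\theta)e^{i\theta\Delta}d\theta|\le n^{-30}$ for all $L^{0.55}\le|\Delta|\le L$.
\end{lemma}

\begin{proof}
(a) Let $V_t(\theta)=\sqrt2t-\Xi_t(\theta)$. Let $\mu_1(\theta)=\mu(\theta)$ if $1+V_t(\theta)\ge t^{1/4}$ for all $t\le r$, and $\mu_1(\theta)=0$ otherwise. After tilting by $\mu(\theta)$, the process $V(\theta)$ is a standard Brownian motion $B$. By the moving boundary estimate of \cite{U},
$$
E\mu_1(\theta)=P[1+B_t\ge t^{1/4}\text{ for all }t\le r]\asymp r^{-1/2}.
$$

Let $|\theta-\theta'|\le1$ and $u=\min(r,-\log|\theta-\theta'|)$. After time $u$, the increments of $\Xi(\theta)$ and $\Xi(\theta')$ are independent of each other and of the past. Brownian motion started at $v\ge-1$ stays above $-1$ for time $t$ with probability $\ll(2+v)/\sqrt{1+t}$. Condition at time $u$ and apply the Cauchy--Schwarz inequality to the two resulting factors. This gives
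$$
E\mu_1(\theta)\mu_1(\theta')\ll\frac{E[e^{2u-2\sqrt2V_u}(2+V_u)^2;\ 1+V_u\ge u^{1/4}]}{1+r-u}\ll\frac{e^{u-u^{1/4}}}{1+r-u},
$$
where we used $Ee^{u-\sqrt2V_u}=1$. Integration gives $E(\int_0^1\mu_1)^2\ll1/r$. By the Paley--Zygmund inequality, (a) holds for $\mu_1$.

The same conditioning, with the barrier used only for $\theta$ at time $u$, gives $E\mu_1(\theta)\mu(\theta')\ll e^{u-u^{1/4}}$. Now
$$
\lambda(\theta)\ge\mu_1(\theta)-n^{100}\mu_1(\theta)\int_{\theta-\delta}^{\theta+\delta}\mu.
$$
Only $u\ge r/2$ occurs in the last term, so its mean is negligible. This proves (a).

(b) Condition on $\Xi_{r/2}$ and put $w(\theta)=E[\lambda(\theta)\mid\Xi_{r/2}]$. The increments of $\Xi_{r/2}$ over a distance $h$ have variance at most $2L^{1/2}h$. By Markov's inequality and \eqref{chain}, with probability $1-O(n^{-10})$ we have $\int_0^1w\le n^{10}$ and
$$
|\Xi_{r/2}(\theta+h)-\Xi_{r/2}(\theta)|\le L^{-0.02}\qquad(|\theta|\le3,\ 0\le h\le\pi L^{-0.55}).
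$$
Assume these bounds. If $\mu$ is multiplied by a function with values in $[e^{-a},e^a]$, then $\lambda$ changes by a factor in $[e^{-2a},e^{2a}]$. Since $\Xi_r-\Xi_{r/2}$ is stationary and independent of $\Xi_{r/2}$, it follows that $w(\theta+h)=(1+O(L^{-0.02}))w(\theta)$ on $[0,1]$. Translation by $h=\pi/|\Delta|\le\delta$ changes the sign of $e^{i\theta\Delta}$. Therefore
$$
\Big|\int_0^1w(\theta)e^{i\theta\Delta}d\theta\Big|\ll L^{-0.02}n^{10}+n^{-100},
$$
where the second term accounts for the two ends of the interval.

Cut $[0,1]$ into consecutive cells of length $\delta$, the last possibly shorter. The integrals of $\lambda(\theta)e^{i\theta\Delta}$ over the cells are bounded by $n^{-100}$. Their conditional variances sum to at most $n^{-100}\int_0^1w\le n^{-90}$. The field $\Xi_r-\Xi_{r/2}$ has range of dependence $\delta$, so the cells in one residue class modulo $5$ give conditionally independent integrals. By Bernstein's inequality,
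$$\Big|\int_0^1(\lambda-w)e^{i\theta\Delta}d\theta\Big|\le n^{-32}$$
except with conditional probability $O(e^{-n^2})$. The left side is $L$-Lipschitz in $\Delta$. A union bound over a grid of mesh $L^{-2}$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spec}]
We compare the Euler product with a Gaussian field, an idea used by Saksman and Webb \cite{SW}. Let $v_0=b^2$, so that $e^r=1/(\sigma v_0)$, and let $1/v_0\le|\tau|\le T$. We have
$$
\log|F_y(s)|^2=2\re\sum_{p\le y}f(p)p^{-s}\mp\re\sum_{p\le y}f(p)^2p^{-2s}+O(1).
$$
In the Rademacher model the second term equals $-\log|\zeta(2s)|+O(1)$. This is at least $-C\log v_0$, since $\zeta(2s)\ll\log T+1/|\tau|$. In the Steinhaus model the primes up to $e^{v_0}$ contribute $O(\log v_0)$ to the second term. For the remaining primes, the supremum over $|\tau|\le T$ has mean $\ll Te^{-v_0/3}$, as one sees by integrating the derivative and using orthogonality. So in both models, outside an event of negligible probability, the second term is at least $-C\log v_0$ for all our $\tau$.

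Put $a(v)=e^{-\sigma v}v^{-1/2}$ for $v_0<v\le\log y$, and $a(v)=0$ otherwise. For independent real Brownian motions $W_1,W_2$ let
$$
Y(\tau)=\int_0^\infty a(v)\big(\cos(\tau v)\,dW_1(v)+\sin(\tau v)\,dW_2(v)\big).
$$
Write $Y^\sharp=Y$ in the Steinhaus model and $Y^\sharp(\tau)=(Y(\tau)+Y(-\tau))/\sqrt2$ in the Rademacher model. Apply Lemma \ref{couple}, with $W=(W_1+iW_2)/\sqrt2$ or $W=W_1$ respectively, and integrate by parts. Outside an event of negligible probability,
$$
2\re\sum_{e^{v_0}<p\le y}f(p)p^{-s}=\sqrt2\,Y^\sharp(\tau)+O(1)\qquad(|\tau|\le T).
$$

Define $\tilde Y$ from the same $W_1,W_2$, with $a$ replaced by the function $\tilde a\ge0$ given by
$$
\tilde a(v)^2=\frac1v\int_{\sigma v}^{v/v_0}\frac{2(1-\cos\xi)}{\pi\xi^2}\,d\xi.
$$
The integrand has cosine transform $\kappa$, so $\tilde Y$ has the law of $\tau\mapsto\Xi_r(v_0\tau)$. In the Rademacher model $\tilde Y^\sharp$ also has this law on $\tau\ge1/v_0$, because $\tilde Y$ has range of dependence $1/v_0$. In that model we construct $\nu$ for $\tau>0$ and then reflect it. Define $\mu$ and $\lambda$ by \eqref{lam}, with $\tilde Y^\sharp(\theta/v_0)$ in place of $\Xi_r(\theta)$.

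On the ranges $v\le v_0$, $v_0<v\le1/\sigma$ and $v>1/\sigma$, the difference $|a^2-\tilde a^2|$ is $O(1/v_0)$, $O(\sigma+v_0/v^2)$ and $O(1/(\sigma v^2))$ respectively. Thus $\int|a^2-\tilde a^2|\ll1$. Consequently $Y^\sharp(\tau)-\tilde Y^\sharp(\tau)$ has bounded variance and bounded covariance with $\tilde Y^\sharp(\tau)$. After tilting by $\mu(v_0\tau)$ it is Gaussian with bounded mean and variance. The tilt does not affect the primes up to $e^{v_0}$.

Let $\mathcal B$ be the set of our $\tau$ for which
$$
|Y^\sharp(\tau)-\tilde Y^\sharp(\tau)|+\Big|\sum_{p\le e^{v_0}}f(p)p^{-s}\Big|>(\log n)^{2/3}.
$$
By the Gaussian tail bound and Hoeffding's inequality,
$$E\int_{\mathcal B}\mu(v_0\tau)\,d\tau\ll T\exp\big(-c(\log n)^{4/3}/\log v_0\big),$$
which is negligible. So, outside an event of negligible probability, $\int_{\mathcal B}\mu(v_0\tau)d\tau\le n^{-100}$ and
\begin{equation}\label{comp}
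|F_y(s)|^2\ge Le^{-C(\log n)^{2/3}}\mu(v_0\tau)\qquad(\tau\notin\mathcal B).
\end{equation}

In each interval $[k/b,(k+1)/b]$ fix at least $b/5$ subintervals of length $1/v_0$, at distance at least $2/v_0$ from each other and from the endpoints. By Lemma \ref{chaos}(a) and independence, one of them satisfies
$$\int_{I_k}\lambda(v_0\tau)\,d\tau\ge c/(v_0\sqrt n),$$
except with the negligible probability $(1-c)^{b/5}$. We take $I_k$ to be the first such subinterval. With probability $1-O(n^{-6})$, the bound of Lemma \ref{chaos}(b) holds, after rescaling, on all the $O(Tv_0)$ fixed subintervals.

On $[k/b,(k+1)/b]$ let $\nu$ be the multiple of $1_{I_k\setminus\mathcal B}\lambda(v_0\tau)d\tau$ with mass $\gamma/b$. The multipliers are $\ll b\exp(-(\log n)^{3/4})$. Hence \eqref{dom} follows from \eqref{comp}, and the left side of \eqref{four} is $O(Tbn^{-30}+n^{-100})$.
\end{proof}

\subsection{The decomposition}

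For admissible $\nu$, let $G$ be the centered Gaussian process on $[0,\infty)$ with
\begin{equation}\label{cov}
E\,G(t)\overline{G(t')}=\int t^s\,\overline{(t')^s}\,|s|^{-2}d\nu(\tau).
\end{equation}
It vanishes at $0$, is smooth on $(0,\infty)$, and is self-similar of index $\frac12+\sigma$.

\begin{theorem}\label{dec}
There are a random admissible $\nu$, a random step function $H$ with $H(0)=0$, and a process $G$ with the following properties. Given $(\nu,H)$, the process $G$ is centered Gaussian with covariance \eqref{cov}. On an event $\Omega_X$ of probability $1-O(n^{-2})$,
$$
\sup_{z\le x}|M(z)-H(z)-\sqrt X\,G(z/X)|\le\sqrt x/n\qquad(X\le x\le X').
$$
\end{theorem}

\begin{proof}
Let $\mathcal F$ be generated by the variables used in Proposition \ref{spec}. If that construction fails, take $\nu=\gamma\,d\tau$, $H=0$ and an independent $G$. Suppose that it succeeds.

Let $\eta=L^{-30}$. By Lemma \ref{osc} and a union bound, with probability $1-O(1/L)$ we have, for all $z\le X^2$,
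\begin{equation}\label{crude}
|M(z)|\le L^3\sqrt z,\qquad |M(z)-M(z')|\le\sqrt z/L\ \text{ if }z\ge\sqrt X,\ |z'-z|\le2\eta z.
\end{equation}
Put $K(z)=\eta^{-1}\int_0^\eta M_y(ze^{-w})dw$. Since $X'<y^2$, for $z\le X'$ we have
$$
\eta^{-1}\int_0^\eta M(ze^{-w})dw=K(z)+\sum_{p>y}f(p)K(z/p).
$$
Apply Lemma \ref{couple} to the primes in $(y,X']$, independently of $\mathcal F$, and set
$$
A(z)=\int_{\log y}^\infty K(ze^{-v})e^{v/2}v^{-1/2}dW(v).
$$
The function $K(ze^{-v})$ vanishes for $v\ge\log z$. For $v\ge\log y$, \eqref{crude} bounds its derivative in $v$ by $2\eta^{-1}L^3\sqrt ze^{-v/2}$. Integration by parts gives, outside an event of negligible probability,
\begin{equation}\label{MA}
M(z)=K(z)+A(z)+O(\sqrt z/L)\qquad(X^{0.9}\le z\le X').
\end{equation}

Let $z_i=X^{0.9}e^{i\eta}$ run over the $O(L^{31})$ such points of $[X^{0.9},X']$. To complete the range of integration we use the shift by $\sigma$, as in \cite{HNR,H1}. With a new independent two-sided Brownian motion $W'$, put
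$$
U(z)=L^{-1/2}\int_{-\infty}^{\log y}K(ze^{-v})e^{v/2+\sigma(v-L)}dW'(v).
$$
Given $\mathcal F$, the variance of $U(z_i)$ is at most $e^2z_i\Theta$, where
$$\Theta=L^{-1}\int_{X^{1/5}}^\infty|K(w)|^2w^{-2-2\sigma}dw.$$
As $E|K(w)|^2\le w$, we have $E\Theta\le e^{-2b/5}$. So, outside an event of negligible probability, $\Theta\le n^{-10}$ and $|U(z_i)|\le n^{-2}\sqrt{z_i}$ for all $i$.

For $\log y\le v\le\log X'$ we have $1/v\gg L^{-1}e^{2\sigma(v-L)}$. By \eqref{mellin} and Plancherel's theorem, for any scalars $c_i$,
\begin{align*}
\operatorname{Var}\Big(\sum c_i(A+U)(z_i)\,\Big|\,\mathcal F\Big)
&\gg\frac{X^{-2\sigma}}L\int_{\mathbb R}\Big|\sum c_iK(z_ie^{-v})\Big|^2e^{(1+2\sigma)v}dv\\
&=\frac{X^{-2\sigma}}{2\pi L}\int_{\mathbb R}\Big|\sum c_iz_i^s\Big|^2\Big|\frac{F_y(s)}s\cdot\frac{1-e^{-\eta s}}{\eta s}\Big|^2d\tau.
\end{align*}
The last fraction is $1+o(1)$ for $|\tau|\le T$. Write $\Gamma(z)=\sqrt XG(z/X)$. By \eqref{dom} and $b\to\infty$, the conditional covariance matrix of $((A+U)(z_i))_i$ dominates that of $(\Gamma(z_i))_i$. We can therefore realize
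$$(A+U)(z_i)=\Gamma(z_i)+R_i,$$
where, given $\mathcal F$, the Gaussian vector $(R_i)$ is independent of $G$. Let $H=K(z_i)+R_i$ on $[z_i,z_{i+1})$, and $H=0$ below $X^{0.9}$. Then $G$ has the required conditional law. By \eqref{MA}, the error at $z_i$ is $O(n^{-2}\sqrt{z_i})$.

Between the points $z_i$, and below $X^{0.9}$, the function $M$ is controlled by \eqref{crude}. For $\Gamma$ we have $E|\Gamma'(z)|^2\ll n^3/z$ on $(0,X']$. Thus, outside an event of negligible probability, $\int_0^{X^{0.9}}|\Gamma'|\le X^{0.49}$ and $\int_1^{X'}|\Gamma'|^2\le L^2$. By the second bound, $\Gamma$ varies by $O(L\sqrt{\eta z_i})$ on $[z_i,z_{i+1}]\cap(0,X']$. This completes the proof.
\end{proof}

\section{Chung's LIL for random multiplicative functions}

We begin with small deviation estimates for $G$. Section 3.2 then shows that $M^*$ is rarely small, and section 3.3 shows that it is small often enough.

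\subsection{Preliminaries}

Let $\|\cdot\|$ be the supremum norm on $[0,1]$. We need three facts about centered Gaussian variables; the first two can be found in \cite{LS}.

\begin{enumerate}
\item[(G1)] (Talagrand \cite{Ta}.) If $Z(0)=0$ and $E|Z(t)-Z(t')|^2\le|t-t'|$ on $[0,1]$, then $P[\|Z\|\le u]\ge e^{-C/u^2}$ for $0<u\le1$.
\item[(G2)] If $h$ has Cameron--Martin norm $a$, then $P[\|Z+h\|\le u]\ge e^{-a^2/2}P[\|Z\|\le u]$.
\item[(G3)] (Nelson's hypercontractive inequality \cite{Ne}.) If all canonical correlations of the jointly Gaussian vectors $Z,Z'$ are at most $\rho$, then for Borel sets $B,B'$
$$P[Z\in B,\ Z'\in B']\le(P[Z\in B]P[Z'\in B'])^{1/(1+\rho)}.$$
\end{enumerate}

The next lemma says that $G$ behaves like Brownian motion run at speed $\gamma$.

\begin{lemma}\label{ball}
Fix an admissible $\nu$, a positive integer $D$ and a function $h$ on $[0,1]$, real in the Rademacher model.

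\emph{(a)} $E|G(t)-G(t')|^2\ll\gamma|t-t'|$ on $[0,1]$.

\emph{(b)} If $D\le n^{1.1}$, then $P[\|G+h\|\le c\sqrt{\gamma/D}]\le e^{-D}$.

\emph{(c)} Let $D\le n$ and $\omega\ge\sqrt{\gamma/D}$. If $h(0)=0$ and $|h(t)-h(t')|\le\omega$ for $|t-t'|\le1/D$, then
$$
P[\|G+h\|\le3\omega]\ge\exp(-CD^2\omega^2/\gamma).
$$
\end{lemma}

\begin{proof}
For $t'<t\le1$ we have $|t^s-(t')^s|^2/|s|^2\le4\min((t-t')^2/t,\ t/|s|^2)$. Together with \eqref{mass}, this gives (a).

Let $\tilde\nu=\nu+\gamma1_{|\tau|>T}\,d\tau$ and $t_0=e^{-b/4}$. For $\psi\in L^2[t_0,1]$ put $\Phi_\psi(\tau)=\int\psi(t)t^{s-1}dt$. Plancherel's theorem gives $\|\Phi_\psi\|_2\asymp\|\psi\|_2$ and $\|\Phi_\psi'\|_2\le(b/4)\|\Phi_\psi\|_2$. The measures $\tilde\nu$ and $\gamma\,d\tau$ give equal mass to each $[k/b,(k+1)/b]$. Hence
$$
\Big|\int|\Phi_\psi|^2d\tilde\nu-\gamma\|\Phi_\psi\|_2^2\Big|\le\frac{2\gamma}b\|\Phi_\psi\|_2\|\Phi_\psi'\|_2\le\frac\gamma2\|\Phi_\psi\|_2^2,
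$$
and so
\begin{equation}\label{frame}
\int|\Phi_\psi|^2d\tilde\nu\asymp\gamma\|\psi\|_2^2.
\end{equation}

(b) Cut $[1/2,1]$ into $D$ equal intervals, and let $\psi$ equal $c_j$ on the $j$th. Then $|\Phi_\psi(\tau)|^2\le4D\tau^{-2}\sum|c_j|^2$. By \eqref{frame}, the corresponding combination of increments of $G$ has variance
$$
\int|\Phi_\psi|^2d\nu\ge\gamma\Big(\frac cD-\frac{8D}T\Big)\sum|c_j|^2\gg\frac\gamma D\sum|c_j|^2.
$$
So each increment has variance $\gg\gamma/D$ given the preceding ones. If $c$ is small, its conditional probability of lying in a given disc of radius $2c\sqrt{\gamma/D}$ is at most $1/e$. This proves (b).

(c) Let $h_1$ be the linear interpolation of $h$ at the points $j/D$. Then $\|h-h_1\|\le\omega$ and $|h_1'|\le D\omega$. By \eqref{frame} and the Riesz representation theorem, there is $g$ with
$$
\int|g|^2d\tilde\nu\ll D^2\omega^2/\gamma,\qquad \int_{t_0}^1\psi h_1'\,dt=\int\Phi_\psi g\,d\tilde\nu\quad\text{for all }\psi.
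$$
Taking $\psi=1_{[t_0,t]}$, we obtain $h_1(t)-h_1(t_0)=\int(t^s-t_0^s)s^{-1}g\,d\tilde\nu$ for $t\ge t_0$.

Put $h_2(t)=\int t^ss^{-1}g\,d\nu$, and take the real part in the Rademacher model. This function has squared Cameron--Martin norm $\ll D^2\omega^2/\gamma$. By the Cauchy--Schwarz inequality,
$$\|h_1-h_2\|\ll D\omega(T^{-1/2}+t_0^{1/2})=o(\omega).$$
Here, on $[0,t_0]$, each of $h_1,h_2$ is $O(D\omega t_0^{1/2})$. By (G2), (a) and (G1),
$$
P[\|G+h\|\le3\omega]\ge P[\|G+h_2\|\le\sqrt{\gamma/D}]\ge\exp(-CD^2\omega^2/\gamma-CD).
$$
Since $D\le D^2\omega^2/\gamma$, (c) follows.
\end{proof}

Let $\mathcal K$ be the set of integers in $[L,L+1/\sigma]$. With $H,G$ from Theorem \ref{dec}, define for $k\in\mathcal K$ and $0\le t\le1$
$$
H_k(t)=e^{-k/2}H(e^kt),\qquad G_k(t)=e^{-k/2}\sqrt X\,G(e^kt/X).
$$
Given $(\nu,H)$, the process $G_k$ has the law of $a_kG$, where $a_k=e^{\sigma(k-L)}\in[1,e]$. On $\Omega_X$,
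\begin{equation}\label{app}
\|e^{-k/2}M(e^k\,\cdot)-H_k-G_k\|\le1/n\qquad(k\in\mathcal K).
\end{equation}

\subsection{Proof of the lower bound}

Here we prove \eqref{low} and the right-hand inequality of Theorem \ref{freq}. Let $0<\eps<\beta\le0.55$, and let $E_k$ be the event \eqref{Ek}. For $k\in\mathcal K$, \eqref{app} gives $\|H_k+G_k\|\le2n^{-1/4-\beta}$ on $E_k\cap\Omega_X$. With $D=\lceil n^{2\beta-\eps}\rceil$, this bound is $o(\sqrt{\gamma/D})$. Condition on $(\nu,H)$ and apply Lemma \ref{ball}(b). For large $X$ we get
\begin{equation}\label{rare}
P[E_k\cap\Omega_X]\le\exp(-(\log k)^{2\beta-2\eps})\qquad(k\in\mathcal K).
\end{equation}

Take $X_1$ large and $X_{j+1}=X_j'$. Carry out the constructions for all $X_j$ on one space, independently given $f$. Consecutive values of $n$ differ by $\asymp(\log n)^{-2}$, so $\sum_jP[\Omega_{X_j}^c]<\infty$. Thus almost surely all but finitely many $\Omega_{X_j}$ occur.

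If $\beta>1/2$ and $\eps$ is small, the bounds \eqref{rare} are summable in $k$. Then almost surely only finitely many $E_k$ occur. Since $M^*$ is nondecreasing and $\beta$ can be arbitrarily close to $1/2$, this proves \eqref{low}.

If $\beta<1/2$, then $S_\beta(N)$ is at most the sum of an almost surely finite variable, which does not depend on $N$, and a variable of mean at most
$$\sqrt N+N\exp\big(-(\tfrac12\log N)^{2\beta-2\eps}\big).$$
As $\eps$ is arbitrary, Markov's inequality gives the right-hand inequality of Theorem \ref{freq}.\qed

\subsection{Proof of the upper bound}

We prove the left-hand inequality of Theorem \ref{freq}. It implies that, for each $0<\beta<1/2$, almost surely \eqref{Ek} holds for infinitely many $k$. This gives \eqref{up}.

Fix $0<\beta<1/2$ and $\eps>0$ with $2\beta+6\eps<1$. Let $X=e^{N/2}$, so that $\mathcal K\subset[3,N]$ and $|\mathcal K|\sim L/b$. Put
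$$
D=\lceil n^{2\beta+3\eps}\rceil,\qquad\omega=n^{-1/4+\eps}D^{-1/2},\qquad p_*=\exp(-n^{2\beta+6\eps}).
$$
Then $n^{-3/4}\le\omega\le n^{-1/4-\beta-\eps/2}$ and $p_*=L^{-o(1)}$.

Call $k\in\mathcal K$ \emph{good} if $|H_k(t)-H_k(t')|\le3\omega$ whenever $|t-t'|\le1/D$. By Proposition \ref{mod}, the corresponding increments of $e^{-k/2}M(e^k\,\cdot)$ are at most $\omega$ with probability $1-o(1)$. The same holds for $G_k$, by Lemma \ref{ball}(a) and \eqref{chain}. In view of \eqref{app}, each $k$ is good with probability $1-o(1)$, uniformly in $k$. So the number $N_0$ of good $k$ is at least $|\mathcal K|/2$ with probability $1-o(1)$. Condition on a value of $(\nu,H)$ for which this holds, and write $P'$, $E'$ for the conditional probability and expectation.

Let $d=\lceil n^5\rceil$, and let $\xi_{k,j}$ be new independent standard Gaussian variables. Define
\begin{gather*}
Z_k=\big(G_k(j/d)+n^{-3}\xi_{k,j}\big)_{1\le j\le d},\\
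B_k=\Big\{\max_j|H_k(j/d)+Z_{k,j}|\le26\omega\Big\},\qquad p_k=P'[B_k].
\end{gather*}
For good $k$, apply Lemma \ref{ball}(c) to $H_k/a_k$, with $3\omega$ in place of $\omega$. Since $9e<25$ and $D^2\omega^2/\gamma=n^{2\beta+5\eps+o(1)}$, we get $P'[\|H_k+G_k\|\le25\omega]\ge2p_*$. Hence $p_k\ge p_*$.

Next we show that distant events $B_k$ are almost uncorrelated. Let $|k-l|\ge L^{0.7}$, $t,t'\in[1/d,1]$ and $\alpha=\frac12+\sigma$. By \eqref{cov},
$$
E'G_k(t)\overline{G_l(t')}=a_ka_l(tt')^\alpha\int\frac{e^{i\tau\Delta}}{\alpha^2+\tau^2}d\nu(\tau),\qquad\Delta=k-l+\log(t/t').
$$
Insert $(\alpha^2+\tau^2)^{-1}=(2\alpha)^{-1}\int e^{-\alpha|w|+i\tau w}dw$. Use \eqref{four} for $|w|\le|\Delta|/2$, and the trivial bound otherwise. This shows that the covariance is $O(n^{-20})$. The cross-covariance matrix of $Z_k$ and $Z_l$ therefore has norm $O(n^{-15})$, while the covariance matrix of each is at least $n^{-6}I$. So their canonical correlations are at most some $\rho\ll n^{-9}$. By (G3), if $k,l$ are also good,
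$$
P'[B_k\cap B_l]\le p_kp_l\,p_*^{-2\rho}=(1+o(1))p_kp_l.
$$

Let $S=\sum_{k\text{ good}}1_{B_k}/p_k$. Then $E'S=N_0$. Each good pair with $|k-l|<L^{0.7}$ contributes at most $1/p_*$ to $E'S^2$. Thus
$$
E'S^2\le(1+o(1))N_0^2+3N_0L^{0.7}/p_*=(1+o(1))N_0^2.
$$
By Chebyshev's inequality, $S\ge N_0/2$ with conditional probability $1-o(1)$. In that case $B_k$ occurs for at least $p_*|\mathcal K|/4$ good $k$.

It remains to return to $M$. By Gaussian tails, \eqref{chain} and a union bound over at most $e^n$ values of $k$, the following holds with probability $1-o(1)$: all $n^{-3}|\xi_{k,j}|$ are at most $1/n$, and every $G_k$ varies by at most $1/n$ on intervals of length $1/d$. Suppose that this holds and that $\Omega_X$ occurs. If $k$ is good and $B_k$ occurs, then \eqref{app} gives
$$
e^{-k/2}M^*(e^k)\le29\omega+3/n\le(\log k)^{-1/4-\beta}.
$$
Therefore, with probability $1-o(1)$,
$$
S_\beta(N)\ge p_*|\mathcal K|/4\ge N\exp(-(\log N)^{2\beta+7\eps}).
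$$
Since $\eps$ can be arbitrarily small, Theorems \ref{main} and \ref{freq} are proved.\qed

\section{The range and the local time}

This section passes from $M^*$ to the local time by the occupation inequality, in the manner of \cite[\S3]{N}.

\begin{proof}[Proof of Corollary \ref{cor}]
The walk $M$ starts at $0$ and has steps in $\{-1,0,1\}$. Hence $M^*(x)\le R(x)\le2M^*(x)+1$, which gives the assertion on the range. Moreover,
$$
\lfloor x\rfloor=\sum_a\ell(a,x)\le R(x)\max_a\ell(a,x).
$$
The assertion on the local time now follows from \eqref{up}.
\end{proof}

Thus the maximal local time of $M$ infinitely often exceeds the order $\sqrt{x\log\log x}$ of Kesten's law for simple random walk \cite{K}. We have no matching upper bound for it.

\end{document}
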